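\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}
\newcommand\cC{\mathcal C}
\newcommand\cL{\mathcal L}
\newcommand\cX{\mathcal X}
\newcommand\GL{\mathrm{GL}}
\newcommand\an{\mathrm{an}}
\newcommand\cl{\mathrm{cl}}
\newcommand\ev{\mathrm{ev}}
\newcommand\od{\mathrm{odd}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Trianguline representations modulo $2$]{Reductions modulo $2$ of all two-dimensional trianguline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

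\begin{document}
\begin{abstract}
We determine the semisimplified reduction modulo $2$ of every irreducible two-dimensional trianguline representation of $\mathrm{Gal}(\bar\Q_2/\Q_2)$, with no condition on the weight, the slope or the $\cL$-invariant. It is given by the residue of an explicit quotient of determinants. On a region of weight space containing all classical weights of non-trivial conductor, we evaluate this residue as a Laurent polynomial with at most four terms.
\end{abstract}
\maketitle

\section{Introduction}

Let $v$ be the valuation of $\bar\Q_2$ with $v(2)=1$, and let $\wp\subset\bar\Z_2$ be the maximal ideal. For a representation $V$ of $\mathrm{Gal}(\bar\Q_2/\Q_2)$ over $\bar\Q_2$, we write $\bar V$ for its semisimplified reduction. Let $V_{k,a_2}$ be the irreducible crystalline representation with Hodge--Tate weights $0,k-1$ and Frobenius polynomial $X^2-a_2X+2^{k-1}$. Bhattacharya and Venugopal \cite{BV} computed $\bar V_{k,a_2}$ for $0<v(a_2)\le 1$. Slopes that are large compared with $k$ are treated in \cite{BLZ,BeL}, and individual cases can be computed by the algorithm of \cite{Roz}. Recent work on larger bounded slopes \cite{BGV,GM} excludes $p=2$. Here we treat all irreducible two-dimensional trianguline representations for $p=2$. Besides the $V_{k,a_2}$ of arbitrary slope, these include the semistable and the crystabelline representations, and also those which are not de Rham.

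We first fix notation. Let $\chi$ be the cyclotomic character, viewed as the character $x\mapsto x|x|$ of $\Q_2^\times$, and let $\mu_a$ be the unramified character with $\mu_a(2)=a$. A \emph{weight} is a continuous character $\kappa:\Q_2^\times\to\bar\Z_2^\times$ with $\kappa(2)=1$. We attach to it $\epsilon\in\{0,1\}$, $w\in\wp$ and $r\in\bar\Q_2$ by
\[
\kappa(-1)=(-1)^\epsilon,\qquad w=5^{-\epsilon}\kappa(5)-1,\qquad r=\log\kappa(5)/\log 5 .
\]
Let $\cR$ be the Robba ring. After a twist, any irreducible two-dimensional trianguline $V$ fits into a non-split extension
\begin{equation}\label{tri}
0\to\cR(\mu_a\kappa\chi)\to D_{\mathrm{rig}}(V)\to\cR(\mu_a^{-1})\to0,\qquad v(a)>0 .
\end{equation}
The pair $(\kappa,a)$ is called \emph{special} if $\kappa=\chi^r$ with $r\in\Z_{\ge1}$ and $a^2=2^r$. A non-special pair determines $V$. For a special pair $V$ is semistable and depends on an invariant $\cL\in\PP^1(\bar\Q_2)$, normalised in \S\ref{fam}.

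The determinant of $\bar V$ is trivial. So $\bar V$ is determined by the following point of $\PP^1(\bar\F_2)$, where $\omega_2$ is a fundamental character of level two:
\[
c(V)=\begin{cases}\infty&\text{if }\bar V\cong\mathrm{ind}(\omega_2),\\
\lambda+\lambda^{-1}&\text{if }\bar V\cong\mu_\lambda\oplus\mu_{\lambda^{-1}}.\end{cases}
\]
A bar over a number denotes the reduction map $\PP^1(\bar\Q_2)\to\PP^1(\bar\F_2)$.

Fix a primitive cube root of unity $\zeta$. For $q\in\Z/3\Z$ define an operator on locally analytic functions on $\Z_2$ by
\begin{equation}\label{Uq}
(U_qf)(z)=\zeta^q\kappa(1-2z)f\Big(\frac{2z}{2z-1}\Big)+\zeta^{2q}\kappa(-1)f(1-2z).
\end{equation}
These operators have Fredholm determinants (\S\ref{op}). If $v(w)>2$, as happens for crystalline and semistable $V$, one may take for $U_q$ the matrix
\begin{equation}\label{mat}
(U_q)_{m,n}=(-2)^m\left(\zeta^q\binom{r-n}{m-n}+(-1)^\epsilon\zeta^{2q}\binom nm\right),\qquad m,n\ge0 .
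\end{equation}
Our first result is proved in \S3.

\begin{theorem}\label{A}
Let $V$ be any irreducible representation as in \eqref{tri}, and put
\[
C(\kappa,a)=\frac{\det(1-a^{-1}U_0)\,\det(1+a^{-1}U_1)}{\det(1-a^{-2}U_0U_1)} .
\]
\begin{enumerate}
\item If $(\kappa,a)$ is not special, then the numerator and the denominator are not both zero, and $c(V)=\overline{C(\kappa,a)}$.
\item If $(\kappa,a)$ is special, then $c(V)$ is the reduction of
\[
\lim_{y\to0}C\big(\kappa e^{y\log},\,ae^{y\cL/2}\big)\quad\text{if }\cL\neq\infty,\qquad
\lim_{y\to0}C(\kappa,ae^{y})\quad\text{if }\cL=\infty .
\]
Here $\log2=0$, and the limits exist in $\PP^1(\bar\Q_2)$.
\end{enumerate}
\end{theorem}

In the crystalline case finite matrices suffice.

\begin{cor}\label{corA}
Let $k\ge2$ and $v(a_2)>0$. Let $C_k(a)$ be the rational function obtained from $C$ by using the matrices \eqref{mat} with $r=k-2$, $(-1)^\epsilon=(-1)^k$ and $0\le m,n\le k-2$. If $a^2-a_2a+2^{k-1}=0$, then $c(V_{k,a_2})=\overline{C_k(a)}$.
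\end{cor}

This removes the hypothesis $v(a_2)\le1$ of \cite{BV}. In \S5 we compare the two answers for small $k$. For $p\ge5$, semistable representations of weight at most $p+1$ are treated in \cite{CG}; see also \cite{BLL} for large $\cL$-invariants. Our use of limits in part (2) follows Chitrao, Ghate and Yasuda \cite{CGY}.

Our second result, proved in \S4, evaluates the residue of $C$ at all slopes on a region containing every weight with $v(w)\le2$.

\begin{theorem}\label{B}
Let $V$ be irreducible as in \eqref{tri}. Assume that $v(w)\le2$, or that $\epsilon=0$ and $v(w)<3$. Write $a=w^jb$ with $j\in\Z_{\ge0}$ and $0\le v(b)<v(w)$.
\begin{enumerate}
\item If $v(b)=0$, then $c(V)=\overline{b+b^{-1}}$.
\item If $v(b)>0$, then $c(V)$ is the reduction of
$\displaystyle \frac{b^3}{w}+\frac{w^2}{b^3}+2\epsilon\Big(\frac bw+\frac1b\Big)$.
\end{enumerate}
\end{theorem}

If $\kappa=\chi^{k-2}\psi$ with $\psi$ of conductor $2^m\ge4$, then $v(w)=2^{3-m}$. So Theorem \ref{B} covers all irreducible crystabelline representations that are not twists of crystalline ones. In particular it gives the following.

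\begin{cor}\label{corB}
Let $\kappa=\chi^{k-2}\psi$ with $\psi$ of conductor $2^m\ge8$, and let $\rho$ be the distance from $2^{m-3}v(a)$ to the nearest integer.
\begin{enumerate}
\item[(a)] $\bar V$ is irreducible if and only if $0<\rho<1/3$.
\item[(b)] If $\rho=1/3$, then $\bar V$ is a sum of two distinct characters. If $\rho>1/3$, it is trivial.
\end{enumerate}
\end{cor}

Crystabelline reductions were studied by Arsovski \cite{Ars}. For $p\ge11$ and a reducible, very generic reduction, the slopes of trianguline lifts are determined in \cite{LTXZ}; see also \cite{An}. The region $\epsilon=0$, $v(w)<3$ is the one over which Buzzard and Kilford \cite{BK} described the $2$-adic eigencurve of tame level one. The bound $3$ in Theorem \ref{B} is sharp, since the formula fails at $\kappa=\chi^2$ (see \S5). For the weights not covered by Theorem \ref{B}, our answer is the quotient of determinants of the matrices \eqref{mat}. We do not simplify it further.

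We now outline the proofs. As in Breuil's method \cite{Br}, we use the compatibility of the $2$-adic and mod $2$ local Langlands correspondences (LLC). We test the Banach representation $\Pi(V)$ against a one-parameter family of two-dimensional representations of a cocompact subgroup $\Z/3*\Z/2$ of $\GL_2(\Q_2)/2^\Z$. Computed modulo $\wp$, the resulting homology recovers $c(V)$. Computed on locally analytic vectors, it is given by a Fredholm determinant. This proves Theorem \ref{A}. The idea of locating trianguline representations with a given reduction by the Fredholm series of an abstract space of forms appears in \cite{LTXZ}, where projective envelopes are used.

For Theorem \ref{B} we find the Newton polygon of this determinant. Following Liu, Wan and Xiao \cite{LWX}, we match a lower bound against values at classical weights that come from Atkin--Lehner duality. Their bound is designed for $v(w)<1$. To reach $v(w)<3$ we use a lattice with divided powers, and we sharpen the resulting bound by counting forced zeros of minors, as in the work on the ghost conjecture \cite{BP,LTXZ}.

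\section{Background}

Throughout, $E$ is a sufficiently large finite extension of $\Q_2(\zeta)$, with ring of integers $\cO$, uniformiser $\varpi$ and residue field $\F$. We put $\cO_0=\Z_2[\zeta]$.

\subsection{Trianguline representations in families}\label{fam}
Let $\cX$ be the rigid surface of pairs $(\kappa,a)$ with $0<v(a)<\infty$, and put $\delta=\mu_{a^2}\kappa\chi$. We use the following facts from \cite{Co08,Co14} and \cite[\S6.2]{KPX}. The dimensions of $H^0,H^1,H^2$ of $\cR(\delta)$ are $0,1,0$ at a non-special point and $0,2,1$ at a special point. A non-split extension as in \eqref{tri} comes from an irreducible Galois representation unless $r\in\Z_{\ge0}$ and $v(a)\ge r+1$.

At a special point, the inclusion $\cR(\delta)\subset\cR(\chi)$ is an isomorphism on cohomology. By Tate duality, the cup product of $H^1(\cR(\delta))$ with $H^1(\cR)=\mathrm{Hom}(\Q_2^\times,E)$ is therefore perfect. We define $\cL$ by asking that the class of \eqref{tri} be orthogonal to $\log+\cL v$, or to $v$ if $\cL=\infty$. The case $\cL=\infty$ is the crystalline one. Otherwise $\cL$ is the usual $\cL$-invariant, up to the choice of sign.

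Let $\tilde\cX$ be the blow-up of $\cX$ at the special points. We identify tangent vectors to $\cX$ with additive characters $\ell$ by means of the paths $y\mapsto\delta e^{y\ell}$. The next lemma is well known (compare \cite{Co08,CGY}). We recall the argument to make clear that it applies to $p=2$.

\begin{lemma}\label{const}
The points of $\tilde\cX$ parametrise the non-split extensions \eqref{tri} up to scalars. At a special point, the direction $\ell$ corresponds to the class orthogonal to $\ell$. If $\xi\in\tilde\cX$ gives a Galois representation, then all points near $\xi$ give Galois representations with the same reduction.
\end{lemma}

\begin{proof}
By \cite[\S4.4]{KPX}, the cohomology of $\cR(\delta)$ over $\cX$ is a perfect complex compatible with base change. Near a non-special point it is a line bundle in degree $1$. Near a special point it is a map $(f_1,f_2):\cO_\cX^2\to\cO_\cX$ in degrees $1,2$, whose derivative along $\ell$ is, up to sign, the cup product with $\ell$. Hence $f_1,f_2$ are local coordinates, and $\tilde\cX$ classifies the lines in the kernels of the fibres of this map. So $\tilde\cX$ locally carries a family of non-split extensions.

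By \cite[Theorem 0.2]{KL}, a family of $(\varphi,\Gamma)$-modules that is \'etale at a point comes from a family of Galois representations on an affinoid neighbourhood of that point. The Galois group is compact, so the characteristic polynomials are constant modulo $\wp$ on a smaller neighbourhood.
\end{proof}

\subsection{The $2$-adic and mod $2$ LLC}
Let $G=\GL_2(\Q_2)/2^\Z$ and $K=\GL_2(\Z_2)$. Let $\mathcal I$ be the space of finitely supported $\F$-valued functions on the vertices of the Bruhat--Tits tree. Let $T$ be the operator that sums over neighbours, and put $\pi(\lambda_0)=\mathcal I/(T-\lambda_0)$ for $\lambda_0\in\F$. The map $T-\lambda_0$ is injective. The representation $\pi(\lambda_0)$ is irreducible for $\lambda_0\ne1$, while $\pi(1)$ has the Steinberg representation as a submodule, with trivial quotient \cite{BL,Br}.

Let $I(\kappa,a)$ be the space of locally analytic functions $f$ on $\Q_2^2\setminus\{0\}$ such that $f(ux)=(\mu_{a^2}\kappa)(u)f(x)$ for $u\in\Q_2^\times$. The group $G$ acts by $(gf)(x)=a^{-v(\det g)}f(xg)$. If $\delta_1,\delta_2$ are the characters of the submodule and the quotient in \eqref{tri}, this is the locally analytic principal series induced from $\delta_2\otimes\delta_1\chi^{-1}$.

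Let $\Pi=\Pi(V)$ be the unitary Banach representation of $G$ attached to $V$. For the correspondence at $p=2$ see \cite{CDP}. We need three of its properties.
\begin{enumerate}
\item[(L1)] The semisimplified reduction of $\Pi$ is $\pi(0)$ if $\bar V$ is irreducible. It is $\pi(\lambda_0)^{ss}\oplus\pi(\lambda_0^{-1})^{ss}$ if $\bar V=\mu_{\lambda_0}\oplus\mu_{\lambda_0^{-1}}$. See \cite{Ber,CD}.
\item[(L2)] If $r\notin\Z$, then by \cite{Co14} the locally analytic vectors fit into an exact sequence
\[
0\to I(\kappa,a)\to\Pi^\an\to I(\kappa^{-1}\chi^{-2},a^{-1})\otimes(\kappa\chi\circ\det)\to0 .
\]
\item[(L3)] $\Pi$ is the universal unitary completion of $\Pi^\an$ \cite{CD}. That is, $\Pi^\an$ is dense in $\Pi$, and each continuous $G$-invariant seminorm on $\Pi^\an$ is continuous for the norm of $\Pi$.
\end{enumerate}

\subsection{The operator $U$}\label{op}
Write \eqref{Uq} as $U_q=\zeta^qu_1+\zeta^{2q}u_2$, and let $\phi_1(z)=2z/(2z-1)$ and $\phi_2(z)=1-2z$. Let $\cC_h$ be the Banach space of functions on $\Z_2$ that are analytic on each coset of $2^h\Z_2$. For large $h$, uniformly on closed discs of weights, the $u_i$ have norm at most $1$ on $\cC_h$ and map $\cC_h$ into $\cC_{h-1}$. So they are compact. With a variable $\lambda$, put
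\[
J=\begin{pmatrix}\lambda&1-\lambda^2\\1&-\lambda\end{pmatrix},\qquad
U=J\begin{pmatrix}U_0&0\\0&U_1\end{pmatrix},\qquad
P_\kappa(\lambda,t)=\det(1-tU\mid\cC_h^2).
\]
Note that $J^2=1$ and $\det J=-1$. Specialising $\lambda$ gives
\begin{equation}\label{P01}
P_\kappa(0,t)=\det(1-t^2U_0U_1),\qquad P_\kappa(1,t)=\det(1-tU_0)\det(1+tU_1).
\end{equation}
Conjugation by $\mathrm{diag}(1,-1)$ shows that $P_\kappa(-\lambda,-t)=P_\kappa(\lambda,t)$.

By Amice's theorem the functions $\binom zn$ form an orthogonal basis of every $\cC_h$. So the determinants do not depend on $h$, as long as the operators are compact on $\cC_h$. For fixed $\epsilon$, the matrices of $u_1,u_2$ in this basis have entries in $\Z_2[[w]]$, and modulo $2$ they do not depend on $\epsilon$. We conclude:
\begin{equation}\label{int}
\begin{gathered}
\text{the coefficients of $P_\kappa$ and of $\det(1-tU_q)$ lie in $\cO_0[[w]]$,}\\
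\text{and modulo $2$ they do not depend on $\epsilon$.}
\end{gathered}
\end{equation}

Suppose $v(w)>2$, and put $s=(r-\epsilon)/2$. Then $v(s)=v(w)-3>-1$, so the series
\begin{equation}\label{binom}
\kappa(1-2z)=(1-2z)^\epsilon\sum_{l\ge0}\binom sl(4z^2-4z)^l=(1-2z)^r
\end{equation}
converges on a disc of radius greater than $1$. We may then take $h=0$, and \eqref{mat} is the matrix of $U_q$ in the basis $z^n$.

\begin{lemma}\label{theta}
Let $\kappa=\chi^r\psi$, where $r\in\Z_{\ge0}$ and $\psi$ is trivial on $1+2^m\Z_2$ for some $m\ge1$. Let $\cC^\cl\subset\cC_{m-1}$ be the space of functions that are locally polynomial of degree at most $r$, and let $U^\cl$ be the restriction of $U$ to $(\cC^\cl)^2$. With $\kappa'=\chi^{-r-2}\psi$, we have
\[
P_\kappa(\lambda,t)=\det(1-tU^\cl)\,P_{\kappa'}\big(\lambda,(-2)^{r+1}t\big).
\]
\end{lemma}

\begin{proof}
Let $u_i'$ be the operators of weight $\kappa'$. Both $u_i$ and $u_i'$ are compact on $\cC_{m-1}$. Bol's identity gives $(d/dz)^{r+1}u_i=(-2)^{r+1}u_i'(d/dz)^{r+1}$. In the bases of local monomials, the matrix of $u_i$ on $\cC_{m-1}/\cC^\cl$ is thus conjugate to that of $(-2)^{r+1}u_i'$, by a diagonal matrix independent of $i$. Such a conjugation preserves principal minors.
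\end{proof}

\section{Arbitrary weight}

Let $\sigma=\left(\begin{smallmatrix}0&1\\-1&-1\end{smallmatrix}\right)$ and $\iota=\left(\begin{smallmatrix}0&2\\1&0\end{smallmatrix}\right)$. They have orders $3$ and $2$ in $G$. The element $\sigma$ fixes the base vertex $o$ of the tree and permutes its three neighbours cyclically, and $\iota$ reverses an edge at $o$. Hence they generate a free product $\Delta=\langle\sigma\rangle*\langle\iota\rangle$, which is transitive on vertices, and the stabiliser of $o$ in $\Delta$ is $\langle\sigma\rangle$. In particular $G=\Delta K$.

Let $R=\cO\langle\lambda\rangle$, and let $\Delta$ act on $W=Re\oplus Re'$ by $\sigma\mapsto\mathrm{diag}(1,\zeta)$ and $\iota\mapsto J$. For an $\cO[\Delta]$-module $M$, consider the natural map to coinvariants
\[
\partial:\ M\otimes W\longrightarrow(M\otimes W)_\sigma\oplus(M\otimes W)_\iota .
\]
The module $W$ is free over $R[\langle\iota\rangle]$ on the generator $e$, and $3$ is invertible. So the source and the target are exact functors of $M$. By the Mayer--Vietoris sequence, the kernel and the cokernel of $\partial$ are $H_1(\Delta,M\otimes W)$ and $H_0(\Delta,M\otimes W)$. We denote them by $H_1(M)$ and $H_0(M)$.

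\begin{lemma}\label{modp}
Let $\Theta$ be an open bounded $G$-stable lattice in $\Pi$, and let $H=(\Theta\hat\otimes W)_\Delta$. Then $H$ is finite and free over $\cO$. The characteristic polynomial $Q$ of $\lambda$ on $H$ satisfies
\[
\bar Q=\lambda\quad\text{if }c(V)=\infty,\qquad \bar Q=\lambda^2+c(V)\lambda+1\quad\text{otherwise}.
\]
\end{lemma}

\begin{proof}
As a $\Delta$-module, $\mathcal I=\F[\Delta/\langle\sigma\rangle]$. By Shapiro's lemma, $H_1(\mathcal I)=0$ and $H_0(\mathcal I)$ is free over $\F[\lambda]$ on $[o]\otimes e$. In $H_0(\mathcal I)$ we have
\[
T[o]\otimes e=\sum_{i=0}^2\sigma^i\iota[o]\otimes e=3[o]\otimes\iota e=\lambda\,[o]\otimes e .
\]
Hence $H_1(\pi(\lambda_0))=0$ and $H_0(\pi(\lambda_0))=\F[\lambda]/(\lambda-\lambda_0)$.

For the trivial module, $\partial$ sends $e$ to $(1,1)$ and $e'=\iota e-\lambda e$ to $(0,1-\lambda)$. So $H_1=0$ and $H_0=\F[\lambda]/(\lambda-1)$. It follows that $H_0$ and $H_1$ vanish on the Steinberg representation.

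By (L1), every constituent of $\Theta/\varpi$ therefore has $H_1=0$. So $H_1(\Theta/\varpi)=0$, and the characteristic polynomial of $\lambda$ on $H_0(\Theta/\varpi)$ is the product of those of the constituents. This is the polynomial in the statement.

For $\Theta\hat\otimes W$, the map $\partial$ is a map of $\varpi$-adically complete torsion-free modules, and it is injective modulo $\varpi$. Its cokernel $H$ is thus complete and torsion-free, with $H/\varpi=H_0(\Theta/\varpi)$. The lemma follows.
\end{proof}

\begin{prop}\label{key}
If $r\notin\Z$, then $P_\kappa(\lambda,a^{-1})$ is the product of $Q(\lambda)$ and a unit of $E\langle\lambda\rangle$.
\end{prop}

\begin{proof}
Let $N$ be the cokernel of $1-a^{-1}U$ on $\cC_h\hat\otimes W$, for large $h$. As $U$ is compact, $1-a^{-1}U$ is the product of an operator congruent to $1$ and a finite rank perturbation of $1$. So $N$ is presented over $E\langle\lambda\rangle$ by a finite square matrix whose determinant is a unit multiple of $P_\kappa(\lambda,a^{-1})$. It suffices to show that $N\cong H[1/2]$.

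Both modules are finitely generated over $E\langle\lambda\rangle$, a principal ideal domain whose non-zero ideals are generated by the monic $F\in\cO[\lambda]$. So it suffices to compare them modulo each such $F$. Put $W_F=W/FW$, which is finite and free over $\cO$. Then $H[1/2]/F=(\Pi\otimes W_F)_\Delta$.

\emph{Step 1: the principal series.} Let $X=I(\kappa,a)\otimes W_F$. Write $X=X_0\oplus X_\infty$, according as the support lies in $\Z_2\subset\PP^1(\Q_2)$ or in its complement. The element $\iota$ exchanges the two summands, and $X=X_\infty\oplus\sigma X_\infty\oplus\sigma^2X_\infty$. Hence $X_\sigma\cong X_\infty$ and $X_\iota\cong X_0$. In these terms
\[
\partial(x_0,x_\infty)=(x_\infty+Lx_0,\ x_0+\iota x_\infty),
\]
where $Lx_0$ is the component of $(\sigma+\sigma^2)x_0$ in $X_\infty$. So $\partial$ has the same kernel and cokernel as $1-\iota L$ on $X_0$.

Identify $X_0$ with $\bigcup_h\cC_h\otimes W_F$ by $f\mapsto f(z,1)$. Since
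\begin{equation}\label{rows}
(z,1)\iota\sigma=(-2z,1-2z),\qquad(z,1)\iota\sigma^2=(2z-1,-1),
\end{equation}
we get $\iota L=a^{-1}U$. The operator $U$ lowers $h$, so the cokernel can be computed on a single $\cC_h$. Thus $X_\Delta=N/FN$.

\emph{Step 2: the locally analytic vectors.} For the quotient in (L2), the same computation gives the operator $1\pm aU'$, where $U'$ has weight $\kappa^{-1}\chi^{-2}$. This operator is bijective, because $v(a)>0$ and $\|U'\|\le1$ for large $h$. Hence $(\Pi^\an\otimes W_F)_\Delta=N/FN$.

\emph{Step 3: completion.} Let $Y$ be $\Pi^\an\otimes W_F$ or $\Pi\otimes W_F$. The subspace $(\sigma-1)Y+(\iota-1)Y$ has finite codimension, so it is closed by the open mapping theorem. Thus all $\Delta$-invariant linear forms on $Y$ are continuous. Given such a form $\ell$ on $\Pi^\an\otimes W_F$, put
\[
\|f\|_\ell=\sup\{|\ell(gf\otimes x)|:\ g\in G,\ x\in W_F\},\qquad f\in\Pi^\an .
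\]
Since $G=\Delta K$ and $\Delta$ preserves $W_F$, it is enough to let $g$ run over the compact group $K$. So this $G$-invariant seminorm is finite and continuous. By (L3), $\ell$ extends uniquely to a $\Delta$-invariant form on $\Pi\otimes W_F$. By duality, $(\Pi^\an\otimes W_F)_\Delta\to(\Pi\otimes W_F)_\Delta$ is an isomorphism.
\end{proof}

We now remove the condition on $r$.

\begin{prop}\label{all}
Let $A=P_\kappa(0,t)$, and let $B$ be either $P_\kappa(1,t)$ or $\frac{\partial P_\kappa}{\partial\lambda}(0,t)$. View them as functions on $\cX$ by putting $t=a^{-1}$. Let $\xi\in\tilde\cX$ give an irreducible representation $V$. Then $B/A$ defines an analytic map to $\PP^1$ near $\xi$, and its value at $\xi$ reduces to $c(V)$. If $\xi$ is not above a special point, then $A$ and $B$ do not both vanish at $\xi$.
\end{prop}

\begin{proof}
A unit of $E\langle\lambda\rangle$ is a constant times an element of $1+\varpi R$. So at a point with $r\notin\Z$, Lemma \ref{modp} and Proposition \ref{key} give $(A,B)\ne(0,0)$ and $\overline{B/A}=c(V)$.

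In general, let $\Omega$ be a neighbourhood of $\xi$ as in Lemma \ref{const}. Choose distinct $\gamma_1,\gamma_2\in\cO$ whose reductions avoid $0$, $1$ and $c(V)$, and put $F_i=B-\gamma_iA$. At the points of $\Omega$ with $r\notin\Z$ we have
\begin{equation}\label{abs}
|F_1|=|F_2|=\max(|A|,|B|)\ne0 .
\end{equation}
Only countably many weights have $r\in\Z$. So the weight is constant on each irreducible component of the divisor of $F_i$ in $\Omega$. But at each fixed weight, $F_i$ is a power series in $t$ with non-zero constant term. Hence this divisor is supported on the exceptional curves. This proves the last assertion.

By \eqref{abs}, $F_1$ and $F_2$ vanish to the same order along an exceptional curve. So $F_1/F_2$ is a unit near $\xi$. Its M\"obius transform $B/A$ is then an analytic map to $\PP^1$. The reduction of its value at $\xi$ is $c(V)$ by continuity, since the points with $r\notin\Z$ accumulate at $\xi$.
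\end{proof}

\begin{proof}[Proof of Theorem \ref{A} and Corollary \ref{corA}]
By \eqref{P01}, $C=P_\kappa(1,a^{-1})/P_\kappa(0,a^{-1})$. The paths in Theorem \ref{A}(2) have directions $\log+\cL v$ and $2v$, so their lifts to $\tilde\cX$ pass through the point attached to $V$. The theorem now follows from Proposition \ref{all}.

The representation $V_{k,a_2}$ has parameters $(\chi^{k-2},a)$, with $\cL=\infty$ if this pair is special. Apply Lemma \ref{theta} with $m=1$. As $v(a)<k-1$, the second factor there is congruent to $1$ modulo $\wp$, by \eqref{int}. This gives the corollary.
\end{proof}

\begin{remark}
The limit in Theorem \ref{A}(2) is the quotient of the $d$-th derivatives at $y=0$ of the numerator and the denominator, where $d$ is the order of $F_1$ along the exceptional curve. These derivatives are not both zero. The integer $d$ does not depend on $\cL$. Taking $\cL=\infty$ shows that it is the multiplicity of $a$ as a common root of the numerator and the denominator of $C_{r+2}$, before cancellation. So in every case a finite approximation to the determinants gives $c(V)$.
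\end{remark}

\section{Weights with $v(w)<3$}

In this section we take $A=P_\kappa(0,t)$ and $B=\frac{\partial P_\kappa}{\partial\lambda}(0,t)$. Then $A$ is even in $t$ and $B$ is odd. For each $\epsilon$ we write
\[
A+B=\sum_{n\ge0}c_nt^n,\qquad c_n\in\cO_0[[w]].
\]
We first compute some values of the $c_n$ at classical weights.

\begin{lemma}\label{AL}
Let $\kappa=\chi^r\psi$ with $r\in\Z_{\ge0}$ and $\psi$ of conductor $2^m\in\{4,8\}$. Put $n=2^m(r+1)$. At this weight the following hold.
\begin{enumerate}
\item[(a)] $v(c_n)=n(r+1)/2$, and $c_{n\pm1}/(2^{\pm(r+1)}c_n)\equiv1\bmod2$. Also $c_1\equiv1\bmod2$.
\item[(b)] $A$ and $B$ have no common zero $t=a^{-1}$ with $0<v(a)\ne r+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $u_1,u_2$ on the unit ball of $\cC_{m-1}$ modulo $2$, in weight $\kappa$ or $\kappa'$. The factors $\kappa(1-2z)$ and $\kappa(-1)$ become $1$. The images of the $u_i$ consist of locally constant functions, and for $l\ge1$ the $u_i$ send functions of $z\bmod2^l$ to functions of $z\bmod2^{l-1}$. So only the constants contribute to the determinants modulo $2$. On the constants, $U_0\equiv0$ and $U_{\pm1}\equiv1$. Therefore
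\begin{equation}\label{ord}
\det(1-tU)\equiv1+\lambda t\mod2 .
\end{equation}
In particular $c_1\equiv1$. The congruence \eqref{ord} also holds for $U^\vee={}^tJ\,\mathrm{diag}(U_0,U_{-1})$ acting on $(\cC^\cl)^2$.

For $f\in\cC^\cl$, let $f_z$ be the binary form of degree $r$ such that $f=f_z(\cdot,1)$ near $z$. Matrices act on forms by $(gF)(x)=F(xg)$. By \eqref{rows},
\[
(u_1f)_z=\psi(1-2z)\,\iota\sigma f_{\phi_1(z)},\qquad(u_2f)_z=\psi(-1)\,\iota\sigma^2f_{\phi_2(z)} .
\]
Let $\{\ ,\ \}$ be a perfect pairing on forms of degree $r$ with $\{gF,gF'\}=(\det g)^r\{F,F'\}$, and put $\langle f,f'\rangle=\sum_{z\bmod2^{m-1}}\{f_z,f'_z\}$.

The shift $z\mapsto z+2^{m-2}$ fixes $\phi_1(z)$ and $\phi_2(z)$ modulo $2^{m-1}$, and it changes the sign of $\psi(1-2z)$. So $\langle u_1f,u_2f'\rangle=\langle u_2f,u_1f'\rangle=0$. Moreover $\psi^2=1$, and $\phi_1$ and $\phi_2$ are two-to-one onto the even and the odd classes respectively. Hence
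\[
\langle U_qf,U_{-q}f'\rangle=2(-2)^r\langle f,f'\rangle .
\]
The operators $U_q$ and $U_{-q}$ are Galois conjugate, and $\dim\cC^\cl=n/2$. So $\det U^\cl=\pm\det U_0\det U_1$ is independent of $\lambda$ and has valuation $n(r+1)/2$. Also, $2^{r+1}(U^\cl)^{-1}$ is the adjoint of $\pm U^\vee$.

Put $\tau=2^{r+1}t$. Lemma \ref{theta} now reads
\begin{equation}\label{fe}
\frac{P_\kappa(\lambda,t)}{t^n\det U^\cl}=\det(1\pm\tau^{-1}U^\vee)\,P_{\kappa'}(\lambda,\pm\tau).
\end{equation}
By \eqref{ord}, the right side is congruent to $(1+\lambda\tau^{-1})(1+\lambda\tau)$ modulo $2$. This gives (a).

For $v(a)<r+1$, part (b) is contained in Proposition \ref{all}. For $v(a)>r+1$, the first factor on the right of \eqref{fe} is non-zero at $\lambda=0$. So a common zero in weight $\kappa$ would give one in the negative weight $\kappa'$, with $v(\tau)<0$. Proposition \ref{all} excludes this too.
\end{proof}

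Next we bound the $c_n$ on the disc $v(w)\ge3$. There $w=25^s-1$, so
\[
\Lambda:=\cO_0[[s]]=\cO_0[[w/8]],\qquad w/8\equiv s\bmod2 .
\]
Put $Z=2z$. For $l\ge0$ and $i\in\{0,1\}$ let
\[
e_{2l+i}=\frac{Z^{2l+i}}{l!},\qquad f_{2l+i}=\frac{Z^i(Z^2-2Z)^l}{l!}.
\]
Let $\mathcal A$ be the $(2,s)$-adic completion of $\bigoplus_n\Lambda e_n$. It is a ring containing $(1-Z)^{-1}$. Since $2^l/l!$ is even for $l\ge1$, we have $f_n\equiv e_n\bmod2\mathcal A$. So the $f_n$ also form a topological basis. By \eqref{binom},
\[
\kappa(1-Z)=(1-Z)^\epsilon\sum_ls(s-1)\cdots(s-l+1)f_{2l}\in\mathcal A .
\]

\begin{lemma}\label{hodge}
The elements $u_1f_n$ and $u_2f_n$ lie in $2^{\,n-\lfloor n/4\rfloor}\mathcal A$.
\end{lemma}

\begin{proof}
The substitution $\phi_1$ sends $Z$ to $2Z/(Z-1)$ and $Z^2-2Z$ to $4Z/(Z-1)^2$. The substitution $\phi_2$ sends them to $2(1-Z)$ and $4Z(Z-1)$. So both images of $f_{2l+i}$ lie in $2^{2l+i}(Z^l/l!)\mathcal A$. Finally $Z^l/l!\in2^{-\lfloor l/2\rfloor}\mathcal A$, because $v(l!)=\lfloor l/2\rfloor+v(\lfloor l/2\rfloor!)$.
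\end{proof}

Thus the operators are compact on $\mathcal A$. Their Fredholm determinants there are the same as before, since the $e_n$ are multiples of the $z^n$. Put
\[
\Sigma(m)=\sum_{n<m}\big(n-\lfloor n/4\rfloor\big),\quad\text{so that}\quad\Sigma(4j+i)=6j^2+3ij+\binom i2\quad(0\le i\le3).
\]
The leading $m\times m$ minor of $U_q$ in the basis $(f_n)$ is divisible by $2^{\Sigma(m)}$. Let $D_q(m)\in\F_4[[s]]$ be the reduction of the quotient.

\begin{lemma}\label{zeros}
If $m$ is odd, then $D_0(m)=0$. If $m\equiv2\bmod4$, then $D_\epsilon(m)=0$.
\end{lemma}

\begin{proof}
Let $4\nmid m$, and let $\sum_lp_lw^l$ be the coefficient of $t^m$ in $\det(1-tU_q)$. By Lemma \ref{hodge}, all principal $m\times m$ minors except the leading one are divisible by $2^{\Sigma(m)+1}$. Hence
\[
D_q(m)=\sum_l\overline{2^{3l-\Sigma(m)}p_l}\;s^l .
\]
By \eqref{int}, this is a polynomial of degree at most $\Sigma(m)/3$. If $3\mid\Sigma(m)$, its coefficient in degree $\Sigma(m)/3$ does not depend on $\epsilon$.

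We now bound the degree from below. Let $M(s)$ be the leading $m\times m$ minor of \eqref{mat}, a polynomial in $s$. The passage from $(e_n)$ to $(f_n)$ is unitriangular. So $M$ is the determinant of the first $m$ coordinates of $U_qf_0,\dots,U_qf_{m-1}$ in the basis $(e_n)$. As $e_n\equiv f_n$, the polynomial $2^{-\Sigma(m)}M$ is integral and reduces to $D_q(m)$. So if $D_q(m)\ne0$, its degree is at least the number of zeros of $M$ in $\Z_2$, counted with multiplicity.

Take $\kappa=\chi^r$ with $r\ge m$ and $r\equiv\epsilon\bmod2$. On polynomials of degree at most $r$ we have
\[
U_q=\iota(1+\zeta^q\sigma+\zeta^{2q}\sigma^2)-\iota,\qquad\iota z^n=(2z)^{r-n}.
\]
The first summand has rank $d_q(r)=\#\{0\le l\le r:\ r-2l\equiv q\bmod3\}$. The leading $m\times m$ block of $\iota$ has rank $\max(0,2m-r-1)$. Hence $M$ vanishes at $s=(r-\epsilon)/2$ to order at least $\min(m,r+1-m)-d_q(r)$. So the number of zeros is at least the number of pairs $(r,i)$ with
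\[
r\equiv\epsilon\bmod2,\qquad d_q(r)\le i<m,\qquad r\ge m+i .
\]
We have $d_q(r+6)=d_q(r)+2$. From the first few values one finds that, for $r$ of the given parity, $d_q(r)\le i$ is equivalent to $r\le3i+x_i$. Here $x_i$ depends only on the parity of $i$ and is listed below. The number of pairs is
\[
\sum_{0\le i<m}\max\big(0,\ i+1+\lfloor(x_i-m)/2\rfloor\big).
\]
Summing over even and odd $i$ separately gives the following values.
\[
\begin{array}{c|cc|ccc}
(\epsilon,q)&x_{\rm even}&x_{\rm odd}&m=4j+1&m=4j+2&m=4j+3\\\hline
(0,0)&-2&1&2j^2+j&2j^2+2j+1&2j^2+3j+1\\
(1,0)&1&-2&2j^2+j+1&&2j^2+3j+2\\
(1,1)&-1&0&&2j^2+2j+1&\\\hline
\Sigma(m)/3&&&2j^2+j&2j^2+2j+\frac13&2j^2+3j+1
\end{array}
\]
In four of the six cases the count exceeds $\Sigma(m)/3$, so $D_q(m)=0$. In the other two, $\epsilon=0$, $m$ is odd, and the count equals $\Sigma(m)/3$. The coefficient in that degree is the same as for $\epsilon=1$, so it is zero. Hence $D_0(m)=0$ again.
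\end{proof}

For $j\ge0$ and $i\ge-8j$, write
\[
g_i=w^{-4j^2-ij}c_{8j+i}=\sum_{l\in\Z}g_{i,l}w^l ,
\]
suppressing $j$ from the notation.

\begin{prop}\label{coef}
Let $j\ge0$.
\begin{enumerate}
\item[(a)] For $0\le i\le8$ we have $v(g_{i,l})\ge\max(0,\eta_i-3l)$, where
\[
(\eta_0,\dots,\eta_8)=\begin{cases}(0,0,1,2,3,5,7,9,12)&\text{if }\epsilon=0,\\(0,0,1,1,3,4,7,9,12)&\text{if }\epsilon=1.\end{cases}
\]
\item[(b)] The coefficients $g_{0,0},\,g_{1,0},\,g_{4,1},\,g_{7,3},\,g_{8,4}$ are congruent modulo $2$ to one and the same unit $u$. If $\epsilon=1$, then so are $g_{3,0}/2$ and $g_{5,1}/2$.
\item[(c)] Let $\nu=v(w)$. Between $8j$ and $8j+8$, the slopes of the Newton polygon of $A+B$ are $j\nu$ plus
\[
\begin{array}{ll}
0,\ \frac\nu3,\ \frac\nu3,\ \frac\nu3,\ \frac{2\nu}3,\ \frac{2\nu}3,\ \frac{2\nu}3,\ \nu
&\text{if }\epsilon=0,\ \nu<3,\text{ or }\epsilon=1,\ \nu<\frac32,\\[3pt]
0,\ \frac12,\ \frac12,\ \nu-1,\ 1,\ \nu-\frac12,\ \nu-\frac12,\ \nu
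&\text{if }\epsilon=1,\ \frac32\le\nu\le2 .
\end{array}
\]
The indices $8j+i$ lying on the polygon are those with $i=0,1,4,7,8$, together with $i=3,5$ in the second case. For these $i$, the monomial of $g_i$ named in {\rm(b)} has smaller valuation than all the others.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By Lemma \ref{hodge}, $c_n$ is divisible in $\Lambda$ by $2$ to the power $\Sigma(\lfloor n/2\rfloor)+\Sigma(\lceil n/2\rceil)$. For $n=8j+i$ this exponent is $12j^2+3ij$ plus the $i$-th entry of $(0,0,0,1,2,4,6,9,12)$.

Let $2\le i\le6$ and $m=\lfloor n/2\rfloor$. A principal minor of $U$ can attain this bound only if it uses both copies of $f_0,\dots,f_{m-1}$ and, for odd $n$, one copy of $f_m$. Undo the factor $J$ on the first $m$ pairs of rows. The normalised minor then reduces to $D_0(m)D_1(m)$ for even $n$. For odd $n$ it reduces to $\lambda D_0(m+1)D_1(m)$ or $\lambda D_0(m)D_1(m+1)$. By Lemma \ref{zeros}, these vanish when $\epsilon=0$ or $i$ is even. In those cases the exponent increases by $1$. Thus $c_{8j+i}\in2^{12j^2+3ij+\eta_i}\cO_0[[w/8]]$. Together with \eqref{int}, this is (a).

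(b) and (c). For $0<\nu<3$, part (a) implies
\begin{equation}\label{low}
v(g_i)\ge\lfloor\eta_i/3\rfloor\nu+\min\big(\nu,\ \eta_i-3\lfloor\eta_i/3\rfloor\big).
\end{equation}
If $3\mid\eta_i$, only the monomial with $l=\eta_i/3$ can attain this bound. If $\eta_i\equiv1\bmod3$ and $\nu>1$, only the one with $l=(\eta_i-1)/3$ can.

Apply Lemma \ref{AL}(a) with conductor $8$ and with $r=j-1$ and $r=j$. Both values of $\epsilon$ occur for each $r$, and $w/2$ is an odd $2$-adic integer. We find that $g_{0,0}\equiv g_{1,0}$ and $g_{7,3}\equiv g_{8,4}$ are units. (For $j=0$, the first statement follows from $c_0=1$ and $c_1\equiv1$.)

Now apply the lemma with conductor $4$ and $r=2j$. Here $\epsilon=1$, $w/4$ is odd and $n=8j+4$. We find that $g_3,g_4,g_5$ have valuations $1,2,3$, and that $g_{3,0}/2\equiv g_{4,1}\equiv g_{5,1}/2$ are units. By \eqref{int}, $g_{4,1}$ is a unit for $\epsilon=0$ as well.

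So $g_0,g_1,g_4,g_7,g_8$ have valuations $0,0,\nu,3\nu,4\nu$. If $\epsilon=1$ and $\nu>1$, then $g_3,g_5$ have valuations $1,\nu+1$. By \eqref{low}, the remaining points lie strictly above the polygons described in (c). These pieces form a convex polygon as $j$ varies. This proves (c).

It remains to compare $g_{1,0}$, $g_{4,1}$ and $g_{7,3}$. Take $w=2$ and $a=2^{j+1/3}$. By (c) and Proposition \ref{all}, $c(V)=\overline{g_{1,0}/g_{4,1}}$. But $V$ is defined over $\Q_2(2^{1/3})$, whose residue field is $\F_2$. So this unit is $1$. Taking $a=2^{j+2/3}$ gives $g_{7,3}\equiv g_{4,1}$ in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\nu=v(w)$. At $t=a^{-1}$, the series $A+B$ equals $w^{4j^2}a^{-8j}S$, where $S=\sum_ig_ib^{-i}$. Let $S_\ev$ and $S_\od$ be the sums over even and odd $i$. No pair with $\nu<3$ is special, so Proposition \ref{all} gives $c(V)=\overline{S_\od/S_\ev}$.

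Suppose $v(b)=0$. Then $j\ge1$. By Proposition \ref{coef} for $j-1$ and $j$, we have $S_\od\equiv u(b+b^{-1})$ and $S_\ev\equiv u$ modulo $\wp$. This proves (1).

Suppose $v(b)>0$. The expression in (2) is $S^0_\od/S^0_\ev$, where
\[
S^0_\od=b^{-1}+2\epsilon b^{-3}+2\epsilon wb^{-5}+w^3b^{-7},\qquad S^0_\ev=wb^{-4}.
\]
By Proposition \ref{coef}, the terms of least valuation in $S$ and in $u(S^0_\od+S^0_\ev)$ agree up to factors in $1+\wp$. If there is only one such term, or if the term $i=4$ is among them, then the two quotients have the same reduction. What remains is contained in the case
\[
\epsilon=1,\qquad\tfrac32\le\nu\le2,\qquad v(b)\in\{\tfrac12,\ \nu-\tfrac12\},
\]
where two odd terms may cancel. The substitution $b\mapsto w/b$, $g_i\mapsto w^{i-4}g_{8-i}$ preserves the estimates and congruences of Proposition \ref{coef}, and it preserves the formula in (2). So we may assume that $v(b)=\frac12$.

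Let $\equiv$ now denote congruence modulo elements of valuation greater than $v(wb^{-3})=\nu-\frac32$. Both $g_1-u$ and $g_3/2-u$ have valuation at least $\nu-1$. So do the terms of $bS$ with $i<0$ or $i>4$, by the shape of the Newton polygon. Hence, with $\theta=g_{2,0}/(2u)\in\cO_0$,
\begin{equation}\label{fine}
u^{-1}bS_\od\equiv1+2b^{-2}\equiv bS^0_\od,\qquad u^{-1}bS_\ev\equiv b(1+2\theta b^{-2})+wb^{-3}.
\end{equation}
If $\nu<2$, then $b(1+2\theta b^{-2})\equiv0$ and we are done.

Let $\nu=2$. We claim that $\bar\theta=1$. Over the circle $v(w)=2$, the series $bS_\od$ in the variable $b^2$ has exactly one zero of valuation $1$. By Weierstrass preparation this zero is an analytic function of $w$, and it satisfies $\overline{b^2/2}=1$. Substituting it into $S_\ev$ gives an analytic function on the circle, whose reduction is $\bar u(1+\bar\theta+\overline{w/4})$. If $\bar\theta\ne1$, this function has a zero. So $A$ and $B$ have a common zero with $v(w)=2$ and $v(a)\notin\Z$. This contradicts Proposition \ref{all} if $r\notin\Z_{\ge0}$. If $r\in\Z_{\ge0}$, then $v(w)=2$ forces $\kappa\chi^{-r}$ to have conductor $4$, and we contradict Lemma \ref{AL}(b). The claim follows.

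Now \eqref{fine} gives $u^{-1}b(S_\ev-bS_\od)\equiv bS^0_\ev$. So $S_\ev/S_\od-b$ and $S^0_\ev/S^0_\od$ have the same reduction. Since $b\in\wp$, this proves (2).
\end{proof}

\section{Numerical examples}

The examples below come directly from the finite matrices $U^\cl$ of Lemma \ref{theta}. They are not used in the proofs. We write $\sqrt{-3}=\zeta-\zeta^2$.

\subsection*{Crystalline representations}
Table 1 gives $C_k$ in terms of $a_2=a+2^{k-1}/a$. In each row, $\overline{C_k}$ agrees with the value given by the theorems of \cite{BV}.

\begin{center}
Table 1\\[3pt]
\renewcommand{\arraystretch}{2.2}
\begin{tabular}{|c|c|c|c|}\hline
$k$&$C_k$&slope&$c(V_{k,a_2})$ by \cite{BV}\\\hline
$4$&$\dfrac{(a_2-8)(a_2-1)}{a_2^2+14}$&$v(a_2)=1$&$\overline{a_2/2}$\\\hline
$5$&$\dfrac{(a_2^2-114)(a_2-5\sqrt{-3})}{a_2(a_2^2+42)}$&$0<v(a_2)<1$&$\overline{(a_2^2-18)/(4a_2)}$\\\hline
$6$&$\dfrac{(a_2-26)(a_2^2-7a_2+150)}{a_2(a_2^2+266)}$&$v(a_2)=1$&$\overline{(a_2^2-4)/(2a_2)}$\\\hline
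\end{tabular}
\end{center}

For $k=4$ we have $w=24$. At slope $1$ the formula of Theorem \ref{B} would give $\overline{(a/2)^3}$, whereas the correct value is $\overline{a/2}$. So that theorem does not extend to $v(w)=3$.

\subsection*{Crystabelline representations}
In Table 2 we take $\kappa=\psi$ of finite order and $0<v(a)<1$. The last column is the quotient $C$ formed on $\cC^\cl$.

\begin{center}
Table 2\\[3pt]
\renewcommand{\arraystretch}{2.2}
\begin{tabular}{|c|c|c|c|}\hline
conductor&$\epsilon$&$w$&finite quotient\\\hline
$4$&$1$&$-4/5$&$\dfrac{(a^2-2)(a^2+\sqrt{-3}\,a-2)}{a^4+2a^2+4}$\\\hline
$8$&$0$&$-2$&$\dfrac{(a^4-2a^3+4a-4)(a^4-a^3+2a-4)}{a^8+2a^6+2a^4+8a^2+16}$\\\hline
\end{tabular}
\end{center}

In the first row, $\bar V$ is reducible exactly when $v(a^2+2)\ge3/2$, and then $c(V)=\overline{a(a^2+2)/4}$. In the second row, $c(V)=\overline{a^3/2+4/a^3}$. Both agree with Theorem \ref{B}.

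\end{document}
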